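\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\ea}{\epsilon_1}
\newcommand{\eb}{\epsilon_2}
\newcommand{\del}{\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\hG}{\widehat{\mathcal G}}
\newcommand{\hW}{\widehat W}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\Disc}{\mathfrak D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}

\title{Holomorphic Anomaly and Gap in Gauge Theory\\ to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the partition function of $\mathcal N=2$ $SU(N)$ gauge theory with $N_f<2N$ flavors of arbitrary mass is modular and obeys the extended holomorphic anomaly equation, to all orders in the $\Omega$-background and for every $\beta=-\ea/\eb$. Wherever the Seiberg-Witten curve is nodal, the singular part is a product of double gamma functions. This gives the full $\beta$-dependent gap, which fixes the holomorphic ambiguity. Krefl and Walcher found this structure at low orders for massless $SU(2)$. The proof rests on two blowup equations. It also yields modularity and the gap for five-dimensional pure $SU(N)$ theory, and so for the refined topological string on local $\PP^1\times\PP^1$.
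\end{abstract}

\section{Introduction}

The solution of $\mathcal N=2$ gauge theory by Seiberg and Witten \cite{sw} is global. It describes the whole moduli space of vacua, including the points where monopoles become massless. Instanton counting \cite{nek} gives more detailed information, but only at weak coupling. Its output is the partition function in the $\Omega$-background,
\begin{equation}\label{Z}
Z(a,m,\ea,\eb;q)\,,\qquad \ea=\lambda\beta^{1/2}\,,\quad \eb=-\lambda\beta^{-1/2}\,,
\end{equation}
a series in the instanton parameter $q$ that depends on Coulomb moduli $a$ and masses $m$. The leading term of $\log Z$ as $\lambda\to0$ is the Seiberg-Witten prepotential \cite{no,ny1}. One would like to know the global behavior of all the other terms.

Krefl and Walcher \cite{kw} proposed an answer for general $\beta$, building on work of Huang and Klemm at $\beta=1$ \cite{hk1}. The terms should have modular completions that obey the holomorphic anomaly equation \cite{bcov} in its extended form \cite{wal}. At a monopole point each should have a prescribed leading pole and no subleading poles, and this gap should fix the holomorphic ambiguity. They supported the proposal by matching low orders for $SU(2)$ with $N_f\le3$ massless flavors. Later they traced the extension to a shift of the masses \cite{kw2}. Further models were matched in \cite{hk2,hkk}.

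Most all-order results concern two special backgrounds. At $\beta=1$, topological recursion gives the anomaly equation \cite{emo}, and the gap has recently been proven \cite{iilz,bri,ccfz}. At $\eb=0$, see \cite{hua} for gauge theory; for local $\PP^2$ the anomaly equation is proven in \cite{bfgw} and the gap in \cite{li}. For general $\beta$, Brini and Schuler \cite{bs} proved modularity, the anomaly equation and the leading conifold pole for their refined Gromov-Witten invariants of local $\PP^2$. The preprint \cite{ad} matches solutions of the refined anomaly equation with irregular conformal blocks for rank one Argyres-Douglas theories. We know of no proof of the proposal of \cite{kw} for the instanton sum \eqref{Z}, even for pure $SU(2)$.

In this paper we give such a proof, for \emph{any rank, any $N_f<2N$, any masses and any $\beta$}. Our tool is the blowup equations of Nakajima and Yoshioka \cite{ny1,ny3}. Huang, Sun and Wang \cite{hsw} observed that equations of this type are modular and can be written at the conifold point. Strong-coupling versions for $SU(2)$ were checked in \cite{gms}. Sun \cite{sun} found that they are consistent with the refined anomaly equation, and a link between the two in the self-dual limit appears in \cite{bgmt}. Our contribution is a recursion, extracted from two blowup equations, that \emph{remains regular at a node} once a double gamma function has been divided out. This proves the gap on every sheet of the analytic continuation. Modularity then follows, since the moduli space is simply connected when the discriminant is put back.

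We state the results in section \ref{amp}. Sections \ref{rec} and \ref{dual} set up the recursion and carry it to other duality frames. Section \ref{gap} proves the gap and its global consequences, and section \ref{ext} derives the anomaly equation. We return to the models of \cite{kw} in section \ref{ex} and treat five dimensions in section \ref{top}. The appendices contain our conventions, the three results on instanton counting that we take from the literature, and two computations on the curve.

\section{The Amplitudes}\label{amp}

We write $\hbar=\ea\eb$, $s=\ea+\eb$ and $g=N-1$, and expand
\begin{equation}\label{F}
\hbar\log Z=F=\sum_{d\ge0}F_d(a,m)\,.
\end{equation}
Each $F_d$ is a symmetric homogeneous polynomial of degree $d$ in $\ea,\eb$. All our statements hold order by order in this expansion. We show in section \ref{rec} that $F_1$ does not depend on $a$ or $m$, and elsewhere we drop it.

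The Seiberg-Witten curve is
\begin{equation}\label{curve}
w+\frac{qQ(x)}{w}=P(x)\,,\qquad
\begin{aligned}
Q&=\textstyle\prod_f(x+m_f)\,,\\
P&=x^N+\delta_{N_f,2N-1}\,q\,x^{N-1}+u_2x^{N-2}+\dots+u_N\,.
\end{aligned}
\end{equation}
With $y=2w-P$ it reads $y^2=P^2-4qQ$. It has genus $g$ and two points $\infty_\pm$ at which $y\sim\pm P$. At fixed $q\ne0$, let $\M$ be the affine space of all $u_p$ and $m_f$. Let $\Disc$ be the discriminant of $P^2-4qQ$, and $\M^\circ=\{\Disc\ne0\}$. We abbreviate $u=u_N$, and call a line in $\M$ along which only $u$ varies a $u$-line. We call a zero of $\Disc$ \emph{ordinary} if the curve has a single singular point, which is a node with $Q\neq0$. A generic $u$-line meets only ordinary zeros, and the other zeros have codimension at least two (appendix \ref{appB}).

\paragraph{Frames}
A frame is a symplectic basis of cycles $A_i,B_i$ that avoid the poles of $\lambda_{\rm SW}=x\,dw/(2\pi iw)$. The periods $a,a_D$ satisfy
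\begin{equation}\label{sg}
\frac{\del F_0}{\del a}=-2\pi i\,a_D\,,\qquad \tau=\frac{\del a_D}{\del a}\,,\qquad v=\frac{\del a_D}{\del m}\,,
\end{equation}
where $\tau$ is the period matrix and the last equation defines $v$. Changes of frame are generated by three moves. We let them act on $Z$ as on a wave function, following \cite{wit,abk} and, for $\beta\ne1$, \cite{four}.
\begin{itemize}
\item[(i)] $a'=Ja+Ma_{\rm fl}$ and $a_D'=(J^{T})^{-1}a_D$, where $a_{\rm fl}=m$ is the vector of masses, $J\in GL(g,\Z)$ and $M$ is rational. Here $Z$ is unchanged.
\item[(ii)] $a_D'=a_D+Ha+Mm$, with $H$ integral and symmetric and $M$ rational. Here $F_0$ changes by the corresponding quadratic polynomial.
\item[(iii)] $(a',a_D')=(a_D,-a)$. Here $Z'(a',m)\propto\int d^ga\,e^{2\pi i a\cdot a'/\hbar}Z(a,m)$, expanded formally about the saddle point $a_D=a'$.
\end{itemize}

It is useful to collect the Taylor coefficients of $F$ at a point in
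\begin{equation}\label{W}
W(\xi,\mu)=\exp\Bigl(\frac1\hbar\sum_{d+j\ge3}\frac1{j!}(\xi\cdot\del_a+\mu\cdot\del_m)^jF_d\Bigr)\,.
\end{equation}
We give $\xi,\mu,\ea,\eb$ degree one, so that $\log W$ has only terms of positive degree. For matrices $S=S^T$ and $K$, we put
\begin{equation}\label{gauss}
W^{S,K}(\xi,\mu)=\bigl(e^{\frac\hbar2S^{ij}\del_{\xi^i}\del_{\xi^j}}W\bigr)(\xi+K\mu,\mu)\,.
\end{equation}
In each degree, $\log W^{S,K}$ is a finite sum of connected Feynman graphs. Completing the square in move (iii) gives
\begin{equation}\label{Smove}
\begin{gathered}
W'(\tau\xi,\mu)=W^{(2\pi i\tau)^{-1},\,-\tau^{-1}v}(\xi,\mu)\,,\qquad F_2'=F_2-\tfrac\hbar2\log\det\tau\,,\\
\tau'=-\tau^{-1}\,,\qquad v'=\tau^{-1}v\,,\qquad \del_m^2F_0'=\del_m^2F_0+2\pi i\,v^T\tau^{-1}v\,.
\end{gathered}
\end{equation}
It follows that $W'^{S',K'}(\tau\xi,\mu)=W^{S,K}(\xi,\mu)$ whenever
\begin{equation}\label{law}
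S'=\tau S\tau-\frac{\tau}{2\pi i}\,,\qquad K'=\tau K+v\,.
\end{equation}
The corresponding rule for (i) is $S'=JSJ^T$, $K'=JK+M$. Move (ii) does not change $W$.

\paragraph{Completion}
We define $\hW=W^{S,K}$ with
\begin{equation}\label{SK}
S=\frac1{2\pi i}(\tau-\bar\tau)^{-1}\,,\qquad K=-(\tau-\bar\tau)^{-1}(v-\bar v)\,.
\end{equation}
These obey the rules for all three moves. For $S$, use $\tau'-\bar\tau'=\tau^{-1}(\tau-\bar\tau)\bar\tau^{-1}$. For $K$, use that it is the unique real matrix for which $\tau K+v$ is real. So $\hW$ does not depend on the frame, if $\xi$ is viewed as a tangent vector to $\M$ at fixed masses. It could still depend on the path along which $Z$ was continued from weak coupling.

Now fix a real vector $\rho$ and set $\mu=s\rho$. For $n\ge1$, let $\G^{(n)}$ and $\hG^{(n)}$ be the terms of degree $n$ in $\log W(0,\mu)$ and $\log\hW(0,\mu)$. Then $\G^{(n)}$ is the term of order $\lambda^n$ in $\log Z(a,m+s\rho)$, and it is recovered from $\hG^{(n)}$ in the holomorphic limit $S=K=0$. The mass convention of \cite{kw} is $\rho_f=\frac12$, up to an overall sign \cite{kw2}.

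The singularities are described by the logarithm of the double gamma function, that is, by the expansion of the zeta-regularized Schwinger integral
\begin{equation}\label{delta}
\begin{split}
\delta(t)&=\int_0^\infty\frac{d\sigma}{\sigma}\frac{e^{-t\sigma}}{4\sinh(\ea\sigma/2)\sinh(\eb\sigma/2)}\\
&\sim\frac1\hbar\Bigl(-\frac{t^2}2\log t+\frac{3t^2}4+\frac{\ea^2+\eb^2}{24}\log t\Bigr)+\sum_{n>0}\frac{\lambda^n}{t^n}\Psi^{(n)}(\beta)\,.
\end{split}
\end{equation}

\paragraph{Results}
Let $N\ge2$ and $0\le N_f<2N$. We prove the following.
\begin{itemize}
\item[(A)] \emph{Modularity and anomaly.} The $F_d$ converge at weak coupling and continue analytically along every path in $\M^\circ$. The $\hG^{(n)}$ are single-valued on $\M^\circ$ and obey the extended holomorphic anomaly equation \eqref{hae}.
\item[(B)] \emph{Gap.} Suppose the curve at $p\in\M$ has only nodes. Let $t_j$ be the vanishing periods of the branches of the discriminant through $p$. Choose a frame in which the loops around the nodes are combinations of $A$-cycles. Then, for any path of continuation,
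\begin{equation}\label{gapeq}
\log Z=\sum_j\delta(t_j)+(\text{holomorphic at }p)\,.
\end{equation}
\item[(C)] \emph{Polynomiality.} For $d\ge3$, $F_d$ is a polynomial in $\ea,\eb$ and in the components, in the coordinates $u_p$, of the holomorphic propagator \eqref{Sigma}. Its coefficients lie in $\C[u_p,m_f,q,\Disc^{-1}]$.
\item[(D)] \emph{No ambiguity.} Given $F_0$ and $F_2$, the $\hG^{(n)}$ are determined by \eqref{hae}, by the polar parts \eqref{gapeq}, and by the decay of $\G^{(n)}$ as $u\to\infty$.
\end{itemize}
The anomaly equation is a local consequence of the definition of $\hW$. The substance of (A) is that its solution $\hG^{(n)}$ is globally defined.

\section{The Recursion}\label{rec}

The blowup equations \eqref{NY} have the form
\begin{multline}\label{blow}
\sum_{k\in\Z^g+\sigma_\ell}\chi_\ell(k)\,Z(a+\ea k,m+\ea r_\ell,\ea,\eb-\ea)\,Z(a+\eb k,m+\eb r_\ell,\ea-\eb,\eb)\\
=\delta_{\ell,0}\,Z(a,m,\ea,\eb)\,,\qquad\ell=0,1\,.
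\end{multline}
Here $\chi_\ell(k)$ is a non-zero constant times $e^{2\pi ik\cdot\sigma_\ell'}$, and $\sigma_\ell,\sigma'_\ell,r_\ell$ are constant rational vectors.

For a function $f(\ea,\eb)$, write $f_{(1)}=f(\ea,\eb-\ea)$ and $f_{(2)}=f(\ea-\eb,\eb)$. Note that $1/\hbar_{(1)}+1/\hbar_{(2)}=1/\hbar$. Define
\begin{equation}
L_0f=\frac{f_{(1)}}{\hbar_{(1)}}+\frac{f_{(2)}}{\hbar_{(2)}}-\frac f\hbar\,,\qquad
L_jf=\frac{\ea^{j-1}f_{(1)}-\eb^{j-1}f_{(2)}}{\eb-\ea}\quad(j\ge1)\,.
\end{equation}
If $f$ is a symmetric polynomial of degree $d$, the apparent poles cancel, and $L_jf$ is a polynomial of degree $d+j-2$. In particular $L_01=L_11=L_0s=0$, $L_21=-1$ and $L_1s=L_0\hbar=1$.

With $\del_R=k\cdot\del_a+r_\ell\cdot\del_m$, Taylor expansion turns \eqref{blow} into
\begin{equation}\label{Xi}
\Xi_0=e^{-L_0F}\,,\qquad\Xi_1=0\,,\qquad
\Xi_\ell=\sum_k\chi_\ell(k)\exp\Bigl(\sum_{d\ge0}\sum_{j\ge1}\frac1{j!}\del_R^jL_jF_d\Bigr)\,.
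\end{equation}
Each order of $\Xi_\ell$ is a finite combination of derivatives at $z=0$ of the theta series
\begin{equation}\label{theta}
\vartheta_\ell(z)=\sum_k\chi_\ell(k)\exp\bigl(-\tfrac12\del_R^2F_0+k\cdot z\bigr)\,.
\end{equation}

\paragraph{The theta functions}
In appendix \ref{appB} we identify $\vartheta_\ell$, up to a nowhere vanishing factor, with Riemann's theta function centered at the line bundle $\LL_\ell$ of degree $g-1$, where
\begin{equation}\label{bundles}
\LL_0=\OO(g\,\infty_+-\infty_-)\,,\qquad\LL_1=\OO\bigl((g-1)\,\infty_+\bigr)\,.
\end{equation}
Let $\LL_\ell(z)$ be the twist of $\LL_\ell$ by the point $z/2\pi i$ of the Jacobian. Then
\begin{equation}\label{zeros}
\vartheta_\ell(z)=0\quad\Longleftrightarrow\quad h^0(\LL_\ell(z))>0\,.
\end{equation}

A function on the affine curve has the form $A(x)+B(x)y$. If it is non-constant and regular at $\infty_-$, then $B\ne0$, and it has the same pole order at $\infty_+$ as $2By$. This order is at least $g+1$. Hence
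\begin{equation}\label{h0}
h^0(\OO(g\,\infty_+))=1\,,\qquad h^0(\LL_0)=0\,,\qquad h^0(\LL_1)=1\,.
\end{equation}
The argument applies equally to a curve with one node.

So $\vartheta_0(0)\ne0$ and $\vartheta_1(0)=0$ everywhere over $\M^\circ$. Let $\omega_i$ be the normalized holomorphic differentials. By Riemann's theorem, $\sum_i\del_{z_i}\vartheta_1(0)\,\omega_i$ is non-zero and vanishes on $(g-1)\infty_+$ \cite{fay}. It is therefore a multiple of $dx/y$, as is the variation of $\lambda_{\rm SW}$ with $u$. Comparing $A$-periods, we find that
\begin{equation}\label{V}
V=\sum_i\del_{z_i}\vartheta_1(0)\,\frac{\del}{\del a_i}\quad\text{is a nowhere vanishing multiple of}\quad\frac{\del}{\del u}\,.
\end{equation}
These statements extend to $q=0$, as long as the $a_\alpha-a_\beta$ and $a_\alpha+m_f$ are non-zero. Indeed, after removing overall factors, $\vartheta_0=1+O(q)$ and $\vartheta_1=\sum_\alpha e^{z_\alpha}/P'(a_\alpha)+O(q)$, with $z_N=0$.

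\paragraph{The linear term}
Assign weights $p$, $1$ and $2N-N_f$ to $u_p$, $m_f$ and $q$. By scaling, the far end of any $u$-line is equivalent to a neighborhood of the point $P=x^N+1$, $m=q=0$. It thus lies at weak coupling.

Only instantons contribute to $F_1$, so $F_1=s\sum_{n\ge1}f_nq^n$. In degree zero, $\Xi_1=0$ says that $\vartheta_1(\del_aF_1/s)=0$. If $f_1,\dots,f_{n-1}$ are constant, the coefficient of $q^n$ gives $\del_uf_n=0$ by \eqref{V}. But $f_n$ has weight $1-(2N-N_f)n\le0$, so it tends to a constant as $u\to\infty$. By induction all $f_n$ are constant, and $F_1$ drops out of \eqref{Xi}.

\paragraph{The higher terms}
Let $d\ge2$. In degree $d-2$, the equation $L_0F=-\log\Xi_0$ gives $L_0F_d$ in terms of $F_0,\dots,F_{d-1}$. In degree $d-1$, the only term of $\Xi_1$ that contains $F_d$ is $VL_1F_d$, because the mass derivative comes with $\vartheta_1(0)=0$. So we also know $VL_1F_d$ in terms of lower orders.

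The map $f\mapsto(L_0f,L_1f)$ is injective on symmetric homogeneous polynomials of positive degree. For if $L_1f=0$, then $f_{(1)}=f_{(2)}$, and so $L_0f=(f_{(1)}-f)/\hbar$. If this vanishes too, then $f$ is periodic in $\eb$, hence independent of $\eb$, hence constant by symmetry.

We apply a linear left inverse of this map to $(VL_0F_d,VL_1F_d)$ and obtain
\begin{equation}\label{recursion}
VF_d=\mathcal R_d\,.
\end{equation}
Here $\mathcal R_d$ is a polynomial in derivatives of $F_0,\dots,F_{d-1}$, derivatives of the $\vartheta_\ell$, and $1/\vartheta_0(0)$. The only denominator is $\vartheta_0(0)$, which never vanishes.

This gives convergence. At large $u$, $F_d$ is a formal series in $u_2,\dots,u_{N-1},m,q$. By homogeneity, all but finitely many of its monomials are multiplied by a power $u^{-j/N}$ with $j\ge1$. The series $\del_uF_d$ converges, by \eqref{sg} for $d=0$ and by \eqref{recursion} and induction for $d\ge2$. Integration in $u$ divides the coefficients by $-j/N$, which preserves convergence.

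We now integrate \eqref{sg} and \eqref{recursion} inward from $u=+\infty$. This continues every $F_d$ along every path in a $u$-line that avoids the discriminant, holomorphically in all parameters. The blowup equations persist under the continuation.

\section{Duality}\label{dual}

We next show that \eqref{blow} holds in every frame, with the same $r_\ell$ and new $\sigma_\ell,\chi_\ell$. The mechanism is the modular covariance of a Gaussian operator paired with a theta function, as in \cite{em,hsw}.

Move (i) only relabels the sum. Move (ii) multiplies the summand by $e^{i\pi kHk+2\pi ikMr_\ell}$, which is a constant times a character on $\Z^g+\sigma_\ell$. It remains to treat (iii).

Put $\Theta_\ell=e^{L_0F_2}\vartheta_\ell$. We evaluate \eqref{blow} at $(a+\xi,m+\mu)$ and separate the terms omitted from \eqref{W}. The result is
\begin{equation}\label{Wblow}
\Theta_\ell(\del_\kappa)\,W_{(1)}(\xi+\ea\kappa,\mu+\ea r_\ell)\,W_{(2)}(\xi+\eb\kappa,\mu+\eb r_\ell)\Big|_{\kappa=0}=\delta_{\ell,0}\,W(\xi,\mu)\,.
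\end{equation}
Let $\del_1,\del_2$ act on the first arguments of the two factors. Then $\del_\xi=\del_1+\del_2$ and $\del_\kappa=\ea\del_1+\eb\del_2$, so that
\begin{equation}
\hbar_{(1)}\,\del_1S\del_1+\hbar_{(2)}\,\del_2S\del_2=\hbar\,\del_\xi S\del_\xi-\del_\kappa S\del_\kappa\,.
\end{equation}
The shift by $K$ in \eqref{gauss} moves $\kappa$ by $Kr_\ell$. Hence $W^{S,K}$ satisfies \eqref{Wblow} with $\Theta_\ell(z)$ replaced by $e^{\frac12zSz-z\cdot Kr_\ell}\Theta_\ell(z)$. By \eqref{Smove}, $W'$ therefore satisfies \eqref{Wblow} with
\begin{equation}\label{Thetaprime}
\Theta_\ell'(z)=\exp\Bigl(\frac{z\tau z}{4\pi i}+z\cdot vr_\ell\Bigr)\,\Theta_\ell(\tau z)\,.
\end{equation}

On the other hand, with $\zeta=vr_\ell+\tau z/2\pi i$,
\begin{equation}
\Theta_\ell(\tau z)=e^{L_0F_2-\frac12(r_\ell\cdot\del_m)^2F_0}\sum_k\chi_\ell(k)\,e^{i\pi k\tau k+2\pi ik\cdot\zeta}\,.
\end{equation}
Poisson summation turns the sum into a constant times
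\begin{equation}
(\det\tau)^{-1/2}\,e^{-i\pi\zeta\tau^{-1}\zeta}\sum_{k\in\Z^g-\sigma'_\ell}e^{2\pi ik\cdot\sigma_\ell}\,e^{i\pi k\tau'k+2\pi ik\cdot v'r_\ell+k\cdot z}\,.
\end{equation}
The $z$-dependence of $e^{-i\pi\zeta\tau^{-1}\zeta}$ cancels the exponential in \eqref{Thetaprime}. By \eqref{Smove}, the remaining prefactors convert $F_2$ and $\del_m^2F_0$ into $F_2'$ and $\del_m^2F_0'$. So $\Theta'_\ell$ is the theta series built from $Z'$, and \eqref{Wblow} at $\xi=\mu=0$ is \eqref{blow} for $Z'$. Equation \eqref{Thetaprime} also shows that \eqref{zeros} holds in every frame.

\section{The Gap}\label{gap}

\paragraph{One node}
Continue $Z$ along any path in a $u$-line to the vicinity of an ordinary zero of $\Disc$. Pass to a frame in which $a_1=t$ is the vanishing period. Then $(a,m)$ are local coordinates and the discriminant is $t=0$. By the Picard-Lefschetz formula, $a_{D,1}-\frac{t}{2\pi i}\log t$ and the other periods are holomorphic. Thus, if we write
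\begin{equation}
F=\hbar\,\delta(t)+F^{\rm reg}\,,
\end{equation}
then $F_0^{\rm reg}$ is holomorphic at $t=0$. We must show the same for all $F_d^{\rm reg}$.

We first find the limit of the theta functions. The $k$-th term of \eqref{theta} is $t^{k_1^2/2}$ times a non-vanishing holomorphic function. Divide $\vartheta_\ell$ by the lowest power of $t$, and call the limit $\vartheta_\ell^0$. It is not identically zero. If $k_1\in\Z+\frac12$, it contains the two exponentials $e^{\pm z_1/2}$. Otherwise it contains only one exponential of $z_1$, and its zero set is invariant under translations of $z_1$.

The bundles $\LL_\ell(z)$ extend to the nodal curve. There $z_2,\dots,z_g$ determine the pullback to the normalization, and $e^{z_1}$ scales the gluing at the node. The locus $h^0>0$ is locally the zero set of a holomorphic function of $z$ and the moduli, the determinant of cohomology. By \eqref{h0}, this function is not identically zero on the nodal fiber. Hurwitz's theorem, applied to it and to $\vartheta_\ell$, shows that \eqref{zeros} remains true for $\vartheta_\ell^0$.

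The normalization has genus $g-1$. By the first equation in \eqref{h0}, the pullback of $\LL_1$ has only the constant sections. So on the line $z_2=\dots=z_g=0$, exactly one gluing admits a section. The zero set of $\vartheta_1^0$ is therefore not invariant under translations of $z_1$. Nor is that of $\vartheta^0_0$, which is a translate of it. We conclude that $k_1\in\Z+\frac12$ in both equations, and that
\begin{equation}\label{limits}
\vartheta_0^0(0)\ne0\,,\qquad\vartheta^0_1(z_1,0,\dots,0)=c\,\sinh(z_1/2)\,,\quad c\ne0\,.
\end{equation}
In particular, $t^{-1/8}\vartheta_\ell$ is holomorphic, and $t^{-1/8}V$ is a holomorphic vector field transverse to $t=0$.

For half-integral $n$, the function $\delta$ satisfies
\begin{equation}\label{pn}
e^{\delta_{(1)}(t+n\ea)+\delta_{(2)}(t+n\eb)-\delta(t)}=p_n(t)\,,\qquad
p_n(t)=\prod_{\substack{i,j\in\{\frac12,\frac32,\dots\}\\ i+j<|n|}}\bigl(t+{\rm sgn}(n)(i\ea+j\eb)\bigr)\,.
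\end{equation}
To see this for $n>0$, put $x_i=e^{-\sigma\epsilon_i}$ and $l=n+\frac12$. The three integrands in \eqref{delta} combine to $e^{-t\sigma}\sqrt{x_1x_2}$ times
\begin{equation}
\frac1{x_1-x_2}\Bigl(\frac{x_1^l}{1-x_1}-\frac{x_2^l}{1-x_2}\Bigr)-\frac1{(1-x_1)(1-x_2)}=-\sum_{\substack{i,j\ge0\\ i+j\le l-2}}x_1^ix_2^j\,.
\end{equation}
Each term integrates to the logarithm of one factor of $p_n$. The case $n<0$ follows by reversing the signs of $\ea,\eb$.

We now insert \eqref{pn} into \eqref{blow}. We find that $F^{\rm reg}$ satisfies \eqref{Xi}, with $\chi_\ell(k)$ replaced by $\chi_\ell(k)\,p_{k_1}(t)$. Since $p_{k_1}$ is a polynomial, no logarithm or negative power of $t$ is left in these equations. Its term of degree $j$ in $\ea,\eb$ is $t^{k_1^2/2-1/8-j}$ times a coefficient of polynomial growth in $k_1$, and is absent if the exponent is negative. So at each order the sums over $k$ converge uniformly near $t=0$. The theta series of the new equations are $t^{-1/8}\vartheta_\ell$.

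The derivation of \eqref{recursion} can thus be repeated for $F^{\rm reg}$. Its only denominator is $t^{-1/8}\vartheta_0(0)$, which is non-zero by \eqref{limits}. Hence, if $F^{\rm reg}_0,\dots,F^{\rm reg}_{d-1}$ are holomorphic at $t=0$, so is $t^{-1/8}VF_d^{\rm reg}$. Choose coordinates in which the transverse field $t^{-1/8}V$ is a coordinate derivative, and integrate from a slice on which $t\ne0$. This shows that $F_d^{\rm reg}$ is holomorphic. By induction, \eqref{gapeq} holds at ordinary zeros.

\paragraph{Modularity}
In the frame just used, all coefficients of $W$ are meromorphic in $t$, since the derivatives in \eqref{W} remove the logarithms. The matrices \eqref{SK} are single-valued too, because a circuit of $t=0$ only shifts $\tau_{11}$ by one. So $\hW$ has no monodromy around $t=0$, and this statement does not depend on the frame.

Such loops generate the fundamental group of a generic punctured $u$-line. Hence $\hW$ is single-valued on generic $u$-lines, and by continuity on all of them. It is thus a single-valued real-analytic object on $\M^\circ$.

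Along an arbitrary path in $\M^\circ$, we may transport the frame and recover $W$ from $\hW$ by inverting \eqref{gauss}. The result is real-analytic and is holomorphic at the start, so it is holomorphic throughout. This continues all $F_d$ along the path. It also shows that another path only changes the frame, so that the one-node gap holds for all paths. Apart from \eqref{hae}, we have proven (A).

\paragraph{Several nodes}
In the situation of (B), the $A$-cycles can be drawn on the nodal curve away from nodes and poles, so the $a_i$ are holomorphic at $p$. A combination of the $x^jdx/y$, $j<g$, with vanishing $A$-periods has no residues at the nodes, and is therefore zero. So $(a,m)$ are coordinates at $p$.

Up to loops around poles of $\lambda_{\rm SW}$, each vanishing cycle near $p$ is a loop around one of the nodes. Each $t_j$ is thus linear in $(a,m)$, and the branches of the discriminant are the hyperplanes $t_j=0$. A move of type (i) makes $t_j$ the first coordinate without changing $Z$. By the one-node case, every sheet of $\log Z-\sum_j\delta(t_j)$ extends across the generic points of every branch. This function therefore has no monodromy near $p$, and it extends over the remaining set of codimension two by Hartogs' theorem. This proves (B).

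\paragraph{Polynomiality}
Consider the holomorphic propagator
\begin{equation}\label{Sigma}
\Sigma^{ij}=-\del_{z_i}\del_{z_j}\log\vartheta_0(0)\,.
\end{equation}
By \eqref{Thetaprime}, it transforms like $S$ in \eqref{law}. It is holomorphic over $\M^\circ$, at ordinary zeros in the frame with $a_1=t$, and at generic points of $q=0$. The argument for $\hW$ then shows that $\log W^{\Sigma,0}(\xi,0)$ is single-valued, and this time it is holomorphic.

By the gap, its terms of degree $n$ have poles of order at most $n$ along the discriminant. Write $\xi$ in the basis $\del/\del u_p$ and multiply these terms by $\Disc^n$. Their coefficients are then holomorphic in $(u_p,m,q)$ outside codimension two, hence entire. They are homogeneous with respect to positive weights, hence polynomial. We recover $W(0,0)$ by applying \eqref{gauss} with propagator $-\Sigma$. This proves (C), the analogue of the polynomial structure of \cite{yy}.

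\paragraph{The ambiguity}
Statement (D) now follows by the usual argument \cite{hk1,kw}. Two solutions of \eqref{hae} that agree below order $n$ differ at order $n$ by a function holomorphic in the $u_p$. Their holomorphic limits in any frame differ by the same function. On a generic $u$-line, this function has no poles if both solutions satisfy \eqref{gapeq}, and it tends to zero if both decay. So it vanishes. The gauge theory amplitudes do decay, because $\G^{(n)}$ has weight $-n$.

\section{The Extension}\label{ext}

We now derive the differential equation for $\hG^{(n)}$. The computation is the familiar one for wave functions \cite{bcov,wit}, with the extension produced by a shift as in \cite{shift,kw2}. Let $S,K$ be as in \eqref{SK}, let $\del_i=\del/\del a_i$, and put
\begin{equation}
T=K\mu\,,\qquad Y=(T,\mu)\,,\qquad C_{ijk}=\del_i\del_j\del_kF_0\,,\qquad\Delta_{ij}=F_0'''(\del_i,\del_j,Y)\,.
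\end{equation}
Here $F_0'''$ is the tensor of third derivatives in $(a,m)$. We raise indices with the metric $-S^{-1}=4\pi\,{\rm Im}\,\tau$, and complex conjugation does not act on $\mu$. Differentiating \eqref{SK} gives
\begin{equation}\label{dS}
\del_iS^{jk}=S^{jl}C_{iln}S^{nk}\,,\quad\del_iT^j=S^{jk}\Delta_{ik}\,,\quad
\bar\del_{\bar\imath}S^{jk}=\bar C_{\bar\imath}^{\,jk}\,,\quad\bar\del_{\bar\imath}T^j=-\bar\Delta_{\bar\imath}^{\,j}\,.
\end{equation}
In particular $\bar\del_{\bar\imath}\Delta_{jk}=-C_{jkl}\bar\Delta^{\,l}_{\bar\imath}$. The tensor $\Delta$ is the infinitesimal invariant of \cite{kw} for the term $\mu\cdot\del_mF_0$.

From \eqref{W}, with $X=(\xi,\mu)$, we have
\begin{equation}
(\del_{\xi^i}-\del_i)W=\frac1\hbar\Bigl(\tfrac12F_0'''(\del_i,X,X)+\del_iF_2\Bigr)W\,.
\end{equation}
The operation \eqref{gauss} replaces $X$ by $(\xi+\hbar S\del_\xi,0)+Y$. The resulting terms $SC_iS\del_\xi^2$ and $S\Delta_i\del_\xi$ cancel against the derivatives of $S$ and $T$. What remains is
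\begin{equation}\label{ward}
\del_{\xi^i}\log\hW=D_i\log\hW+\hG^{(0)}_i+\frac1\hbar\Bigl(\Delta_{ij}\xi^j+\tfrac12C_{ijk}\xi^j\xi^k\Bigr)\,,
\end{equation}
where $D_i=\del_i+C_{ijk}S^{kl}\xi^j\del_{\xi^l}$ is the metric connection, and
\begin{equation}
\hG^{(0)}_i=\tfrac12S^{jk}C_{ijk}+\frac1\hbar\Bigl(\del_iF_2+\tfrac12F_0'''(\del_i,Y,Y)\Bigr)\,.
\end{equation}

Set $\hG^{(n)}_i=\del_i\hG^{(n)}$ for $n\ge1$, $\hG^{(n)}_{ij}=D_i\hG_j^{(n)}$ for $n\ge0$, and $\hG^{(-1)}_{ij}=\Delta_{ij}/\hbar$. By \eqref{ward}, the first and second $\xi$-derivatives of $\log\hW$ at $\xi=0$ are $\sum_n\hG_i^{(n)}$ and $\sum_n\hG_{ij}^{(n)}$. By \eqref{gauss} and \eqref{dS},
\begin{equation}
\bar\del_{\bar\imath}\hW=\Bigl(\tfrac\hbar2\bar C_{\bar\imath}^{\,jk}\del_{\xi^j}\del_{\xi^k}-\bar\Delta_{\bar\imath}^{\,j}\del_{\xi^j}\Bigr)\hW\,.
\end{equation}
Dividing by $\hW$ and setting $\xi=0$, we obtain for $n\ge1$
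\begin{equation}\label{hae}
\bar\del_{\bar\imath}\hG^{(n)}=\frac\hbar2\bar C_{\bar\imath}^{\,jk}\Bigl(\hG^{(n-2)}_{jk}+\sum_{\substack{n_1+n_2=n-2\\n_1,n_2\ge0}}\hG_j^{(n_1)}\hG_k^{(n_2)}\Bigr)-\bar\Delta_{\bar\imath}^{\,j}\,\hG_j^{(n-1)}\,.
\end{equation}
At one loop, $\bar\del_{\bar\imath}\hG^{(0)}_j=\frac12\bar C_{\bar\imath}^{\,kl}C_{jkl}-\bar\Delta_{\bar\imath}^{\,k}\Delta_{jk}/\hbar$. Up to the normalization of $C$ and $\Delta$, these are the equations of \cite{kw}. This completes (A). For $\rho=0$ the extension is absent, and we recover the form used in \cite{hk2}.

\section{Examples}\label{ex}

We specialize to $N=2$, $m=0$ and $\rho_f=\frac12$. The boundary conditions observed in \cite{kw} are obtained by setting $m_f=s/2$ in \eqref{gapeq}. The differences of the $t_j$ are residues of $\lambda_{\rm SW}$, and reproduce the flavor charges of the light states \cite{sw}.

\paragraph{$N_f=0,1$}
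All singular fibers are ordinary, and $\G^{(n)}=\lambda^n\Psi^{(n)}/t^n+O(1)$ at each. For $N_f=1$, the curve $y^2=x^4-4qx$ at $u=0$ is smooth. So the amplitudes are regular there to all orders.

\paragraph{$N_f=2$}
At $u=0$ the vanishing periods are $t\pm\frac12(m_1-m_2)$, and at $u=q$ they are $t\pm\frac12(m_1+m_2)$. The singular parts are $2\delta(t)$ and $\delta(t+\frac s2)+\delta(t-\frac s2)$. These are the two different gaps, called $2\Psi^{(n)}$ and $2\Phi^{(n)}$ in \cite{kw}.

\paragraph{$N_f=3$}
There is one ordinary zero, and four branches meet at $u=0$. With $\bar m=\frac12(m_1+m_2+m_3)$, their periods are $t+\bar m$ and $t+m_f-\bar m$. The coefficients $X^{(n)}$, which were left unidentified in \cite{kw}, are therefore given for all $n$ by
\begin{equation}
\delta\bigl(t+\tfrac34s\bigr)+3\,\delta\bigl(t-\tfrac14s\bigr)\sim\dots+X^{(0)}\log t+\sum_{n>0}\frac{\lambda^n}{(2t)^n}X^{(n)}\,.
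\end{equation}
With $b=\beta+\beta^{-1}$ and $c=\beta^{1/2}-\beta^{-1/2}$, Taylor expansion gives
\begin{equation}
X^{(0)}=\frac{5b-18}{24}\,,\quad X^{(1)}=\frac{c^3}8\,,\quad X^{(2)}=\frac{-67b^2+540b-1196}{5760}\,,\quad X^{(3)}=-\frac{c^3(b+6)}{96}\,.
\end{equation}
The first three agree with \cite{kw}. The fourth is printed there with the opposite overall sign.

\section{Topological String}\label{top}

Krefl and Walcher asked whether their structure lifts to the topological string. We prove (A) and (B) for five-dimensional pure $SU(N)$ theory without Chern-Simons term. Up to classical and constant terms, its partition function is the refined vertex partition function of the engineering geometry \cite{ikv}. For $N=2$ that geometry is local $\PP^1\times\PP^1$.

The curve is $w+q/w=P$, with
\begin{equation}
P=X^{-N/2}\bigl(X^N+u_gX^g+\dots+u_1X+(-1)^N\bigr)\,,\qquad X=e^x\,.
\end{equation}
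Its hyperelliptic form $y^2=X^N(P^2-4q)$ has marked points $0_\pm$ and $\infty_\pm$. The role of the mass is played by $m=\log q$, and $\M$ is the affine space of $u_1,\dots,u_g,m$. We allow additive constants in moves (i) and (ii). They affect neither $W$ nor \eqref{blow}.

There are now blowup equations with $r=b-N/2$. The integer $b$ lies in the range $0\le b\le N$ for $\ell=0$, and $1\le b\le g$ for $\ell=1$. By appendix \ref{appB}, their line bundles are
\begin{equation}\label{5dbundles}
\LL_{0,b}=\OO\bigl((g-b)\infty_++b\,0_+-\infty_-\bigr)\,,\qquad\LL_{1,b}=\OO\bigl((g-b)\infty_++(b-1)0_+\bigr)\,.
\end{equation}
We repeat the argument for \eqref{h0} with Laurent polynomials $A,B$. It shows that a function with poles only at $0_+$ and $\infty_+$, of total order at most $g$, is constant. Hence $h^0(\LL_{0,b})=0$ and $h^0(\LL_{1,b})=1$. (For $b=N$, use $\LL_{0,N}\cong\OO(g\,0_+-0_-)$.) The differential that vanishes on the divisor of $\LL_{1,b}$ is $X^{b-1}dX/y$. So the vector field \eqref{V} of this equation is a nowhere vanishing multiple of $\del/\del u_b$.

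We cannot use homogeneity, but we now control all derivatives of $F$. First, the argument of section \ref{rec} shows that $F_1$ is independent of $a$. It vanishes because the instanton terms tend to zero for large $a_\alpha-a_\beta$. Next, $\Xi_{0,0}=\Xi_{0,1}$ in degree zero expresses $\del_m^2F_0$ through the logarithm of a ratio of non-vanishing theta functions. Together with \eqref{sg}, this gives all second derivatives of $F_0$.

For $d\ge2$, the recursions \eqref{recursion} give all $\del F_d/\del u_b$. In degree $d-1$, the equation $\log\Xi_{0,N}=\log\Xi_{0,0}$ gives $N\del_mL_1F_d$ in terms of these and of lower orders. Since $L_0F_d$ is known, we obtain $\del_mF_d=q\del_qF_d$.

All these expressions are holomorphic near $q=0$ and on the universal cover of $\M^\circ$. By induction, the $F_d$ converge and continue along every path. The bundles $\LL_{0,0}$ and $\LL_{1,1}$ are those of \eqref{bundles}, so section \ref{dual} and the proof of the gap apply unchanged. The group $\pi_1(\M^\circ)$ is generated by loops around ordinary zeros, so $\hW$ is single-valued. Section \ref{ext} then gives the anomaly equation.

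\section{Conclusions}

We have shown that the blowup equations force the gap for every $\beta$, and that the gap forces modularity. Direct integration of the anomaly equation therefore reproduces instanton counting to all orders, for all asymptotically free $SU(N)$ theories with fundamental matter.

Our statements concern the expansion in $\ea,\eb$ and not its resummation. We have not described the singularities at Argyres-Douglas points, nor treated $N_f=2N$ or the orientifold relation of \cite{kw}. Other local Calabi-Yau geometries should be accessible once their blowup equations are established and the analogue of \eqref{h0} is checked.

\appendix

\section{Instanton formulae}\label{appA}

\paragraph{Conventions}
Let $a_{\alpha\beta}=a_\alpha-a_\beta$ and $\sum_{\alpha=1}^Na_\alpha=0$. For an $N$-tuple $\vec Y$ of Young diagrams, define the characters
\begin{equation}
\begin{gathered}
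E=\sum_\alpha e^{a_\alpha}\,,\qquad\mathcal V=\sum_\alpha\sum_{(i,j)\in Y_\alpha}e^{a_\alpha-(i-1)\ea-(j-1)\eb}\,,\\
\mathcal T=E^*\mathcal V+e^s\,\mathcal V^*E-(1-e^{\ea})(1-e^{\eb})\mathcal V^*\mathcal V\,,
\end{gathered}
\end{equation}
and let ${\bf e}$ denote the product of weights. With the symmetric masses of \cite{gny}, we set $Z=q^{-\sum a_\alpha^2/2\hbar}Z^{\rm pert}Z^{\rm inst}$, where
\begin{equation}\label{defZ}
\begin{split}
\log Z^{\rm pert}&=\sum_{\alpha,f}\delta(a_\alpha+m_f)-\sum_{\alpha<\beta}\Bigl(\delta\bigl(a_{\alpha\beta}+\tfrac s2\bigr)+\delta\bigl(a_{\alpha\beta}-\tfrac s2\bigr)\Bigr)\,,\\
Z^{\rm inst}&=\sum_{\vec Y}\bigl((-1)^Nq\bigr)^{|\vec Y|}\,\frac{\prod_f{\bf e}(\mathcal V\,e^{m_f-s/2})}{{\bf e}(\mathcal T)}\,.
\end{split}
\end{equation}
In five dimensions $N_f=0$, each weight $x$ becomes $2\sinh(x/2)$, and $\delta$ is replaced in $Z^{\rm pert}$ by
\begin{equation}
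\frac1\hbar\Bigl(-\frac{x^3}{12}+\frac{(\ea^2+\eb^2)\,x}{48}\Bigr)+\sum_{j\ge1}\frac{e^{-jx}}{4j\sinh(j\ea/2)\sinh(j\eb/2)}\,.
\end{equation}
This satisfies \eqref{pn} with the same replacement of factors. The function in \eqref{gapeq} remains \eqref{delta}.

\paragraph{Regularity}
The first result we use is that each coefficient of $q$ in $\hbar\log Z^{\rm inst}$ is regular at $\ea=\eb=0$ \cite{nek,no,ny1,nyK,gny}. By \eqref{defZ}, its Taylor coefficients are polynomial in $m$ and singular only where some $a_{\alpha\beta}$ vanishes (modulo $2\pi i$ in five dimensions).

\paragraph{Prepotential}
The second is the Seiberg-Witten formula for $F_0$ \cite{no,ny1,gnyK}. Take $a_1>\dots>a_N$, $a_\alpha+m_f>0$ and small $q>0$. The branch cuts are then real intervals $I_\alpha$ near $a_\alpha$, and $a_\alpha$ is the period of $\lambda_{\rm SW}$ around $I_\alpha$ on the sheet of $\infty_+$. On that sheet,
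\begin{equation}\label{SW}
\Bigl(\frac{\del}{\del a_\alpha}-\frac{\del}{\del a_{\alpha+1}}\Bigr)F_0=\int_{\max I_{\alpha+1}}^{\min I_\alpha}\log\frac{w^2}{qQ}\,dx\,.
\end{equation}
In five dimensions $Q=1$, and the formula holds up to additive constants. This is \eqref{sg} in the weak coupling frame. There $A_i$ encircles $I_i$, and $B_i$ is the sum of the cycles over the gaps between $I_N$ and $I_i$.

\paragraph{Blowup}
The third is the vanishing theorem of \cite[\S2]{ny3}; see also \cite[\S5]{gny}. Consider framed sheaves on the blowup of $\C^2$ with first Chern class $\ell$ times the exceptional curve. The integral of the matter Euler class over their moduli space equals the integral for $\C^2$ if $\ell=0$, and vanishes if $\ell=1$.\footnote{The matter bundle is $\mathcal V_0$ of \cite{ny3}. Both cases follow from the degree count in the proof of Theorem 2.1 there. Wall-crossing leads to the moduli space for $\C^2$ if $\ell=0$, and to the empty set if $\ell=1$. For the $j$-th term at the wall $i\ge0$, dimension minus matter rank drops by $j\,(i(2N-N_f)+N+j-2\ell)>0$, so the term does not contribute.} After localization, this reads
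\begin{multline}\label{NY}
\sum_{k\in\Z^N,\ \sum k_\alpha=\ell}(-1)^{\sum\alpha k_\alpha}\,Z_{(1)}(a+\ea\tilde k,m+\ea r_\ell)\,Z_{(2)}(a+\eb\tilde k,m+\eb r_\ell)=\delta_{\ell,0}\,Z(a,m)\,,\\
\tilde k_\alpha=k_\alpha-\frac\ell N\,,\qquad(r_\ell)_f=\frac\ell N-\frac12\,.
\end{multline}

To compare conventions, note that the flux $k$ contributes $p_{k_\alpha-1/2}(a_\alpha+m_f)$ to the numerator of the localization formula. For each $\alpha<\beta$, with $n=k_\alpha-k_\beta$, it contributes
\[
(-1)^{n(n+1)/2}\,p_{n-1/2}\bigl(a_{\alpha\beta}+\tfrac s2\bigr)\,p_{n+1/2}\bigl(a_{\alpha\beta}-\tfrac s2\bigr)
\]
to the denominator. By \eqref{pn}, $Z^{\rm pert}$ supplies these polynomials. The signs combine with the $(-1)^N$ in \eqref{defZ} to give the sign in \eqref{NY}.

In five dimensions, \eqref{NY} holds with $m=\log q$ and $r=b-N/2$, in the ranges given in section \ref{top} \cite[Theorem 2.4]{nyK}.

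\section{Curve computations}\label{appB}

\paragraph{The line bundles}
By analytic continuation, it suffices to work in the real chamber of \eqref{SW}. A variation $\eta$ of the parameters changes the periods of $\lambda_{\rm SW}$ by those of $\omega_\eta=-\eta(\log w)\,dx/2\pi i$.

Release the constraint $\sum a_\alpha=0$ by freeing the coefficient of $x^{N-1}$ in $P$. The $a_D$ are invariant under translations of $x$, which raise all $a_\alpha$ and lower all $m_f$ by the same amount. So $\del_R$ acts on $a_D$ like the variation $\eta(a_\alpha)=n_\alpha=k_\alpha-\frac12$ at fixed masses.

The differential $\omega_\eta=-\eta(P)\,dx/(2\pi iy)$ has period $n_\alpha$ around $I_\alpha$. Its only poles are simple ones at $\infty_\pm$, with opposite residues, and
\begin{equation}
2\pi i\,{\rm Res}_{\infty_+}\omega_\eta=-\sum_\alpha n_\alpha=\frac N2-\ell\,.
\end{equation}
Let $e=\min I_N$ be the leftmost branch point. The reciprocity law for the normalized differential $\omega_\eta-\sum_{i\le g}n_i\omega_i$ gives
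\begin{equation}
\del_Ra_D=\tau n+\zeta\,,\qquad\zeta=(N-2\ell)\int_e^{\infty_+}\omega\,,
\end{equation}
where the path runs to the left along the real axis. The gradient of $-\frac12\del_R^2F_0$ with respect to $k$ is $2\pi i\,\del_Ra_D$. Hence, up to a nowhere vanishing factor,
\begin{equation}
\vartheta_\ell(z)=\sum_{n\in(\Z+\frac12)^g}e^{i\pi n\tau n+2\pi in\cdot(\sigma'+\zeta)+n\cdot z}\,,\qquad\sigma'=\Bigl(\frac g2,\frac{g-1}2,\dots,\frac12\Bigr)\,,
\end{equation}
where $\sigma'$ comes from the sign in \eqref{NY}.

This characteristic is the vector of Riemann constants for the base point $e$ \cite[IIIa, \S5]{mum}. The series with $\zeta=0$ is thus the theta function centered at $\OO((g-1)e)$. We add $(N-2\ell)(\infty_+-e)$ and use $2e\sim\infty_++\infty_-$ to obtain \eqref{bundles}.

In five dimensions $\eta$ also varies $\log q$ by $r=b-N/2$. We replace $\omega_\eta$ by its part that is odd under the hyperelliptic involution,
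\[
-\frac{\eta(P)-\frac r2P}{2w-P}\,\frac{dx}{2\pi i}\,,
\]
which has the same periods. With $\nu=\sum n_\alpha=\ell-N/2$, we have $\eta(P)/P\to\mp\nu/2$ as $x\to\pm\infty$. So $2\pi i$ times the residue is $-(\nu+r)/2$ at $\infty_+$ and $(r-\nu)/2$ at $0_+$. This gives
\begin{equation}
\zeta=(N-\ell-b)\int_e^{\infty_+}\omega+(b-\ell)\int_e^{0_+}\omega\,,
\end{equation}
and \eqref{5dbundles} follows.

\paragraph{Generic singularities}
A multiple root of $P^2-4qQ$ at a zero of $Q$ requires $P=Q=Q'=0$, which has codimension two in $\M$. Any other multiple root is a critical point, with critical value $u$, of $\varphi=\pm2\sqrt{qQ}-(P-u)$.

We may add $cx$ to $\varphi$ by varying $u_{N-1}$. (For $N=2$, a translation of $x$ turns this into a change of $u$ and the masses.) For generic $c$, the critical points $x_i$ are non-degenerate by Sard's theorem. The critical values have derivatives $x_i$ with respect to $c$, so they are generically distinct. A generic $u$-line therefore meets only ordinary zeros. No $u$-line lies in the discriminant, since the curve is smooth at large $u$. So the other zeros have codimension at least two.

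In five dimensions with $N\ge3$, the same argument applies to $X^{N/2-1}(\pm2\sqrt q-P)$, with $u_1,u_2$ in place of $u_N,u_{N-1}$. For $N=2$, the singular fibers lie at the four points $u_1=\pm2\pm2\sqrt q$, which are distinct if $q\ne1$.

\end{document}
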